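\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\CK}{{\mathcal{CK}}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Aff}{{\mathbf{Aff}}}
\newcommand{\Sm}{{\mathbf{Sm}}}
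\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\hocolim}{\operatornamewithlimits{hocolim}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}
\title{Hilbert schemes and connective algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective Cohen--Macaulay scheme of pure dimension $n$ over an infinite perfect field, and let $0\le r\le n-2$. We show that the Hilbert scheme of $r$-dimensional subschemes of $X$, stabilized by basic double linkage, represents the connective $K$-homology of $X$ in weight $r$ in the motivic homotopy category. The equivalence is given by the fundamental class of Dai and Levine. It holds with integral coefficients in every characteristic, and the proof does not use resolution of singularities. In particular, two subschemes have the same fundamental class if and only if they can be joined by rational curves in the Hilbert scheme after linkage. For smooth $X$, the groups $K_m(X)$, $m\ge2$, are the algebraic homotopy groups of the stabilized Hilbert scheme of codimension two subschemes.
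\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Segal \cite{Segal} described the connective $K$-homology of a topological space as the homotopy of a space of configurations. Connective algebraic $K$-theory $\CK$ has a much more abstract definition, as the effective cover of the motivic $K$-theory spectrum. Dai and Levine \cite{DL} studied this theory together with its Borel--Moore homology theory $\CK'_{*,*}$. They identified $\CK'_{2r,r}(X)$ with the image of $K_0(\sM_{(r)}(X))$ in $K_0(\sM_{(r+1)}(X))$, where $\sM_{(r)}(X)$ is the category of coherent sheaves of dimension at most $r$. A closed subscheme $Z\subset X$ of dimension at most $r$ therefore has a {\em fundamental class} $[Z]_{CK}\in\CK'_{2r,r}(X)$, the class of $\sO_Z$. In characteristic zero, they also obtained $\CK'_{2*,*}$ from algebraic cobordism by a change of coefficients, and so described these groups by means of varieties mapping to $X$.

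We give a description of the higher groups, and of the underlying motivic spaces, which is valid in any characteristic. It says that the fundamental class is the only stable homotopy invariant of a flat family of subschemes.

Let $k$ be an infinite perfect field and let $X\subset\P^N_k$ be a Cohen--Macaulay closed subscheme of pure dimension $n$. Fix $r$ with $0\le r\le n-2$ and set $c=n-r$. Let $Z\subset X\times S$ be a flat family of subschemes of dimension at most $r$. Take forms $g_1,\dots,g_{c-1}$ of degree $e$ in the ideal $I_Z$, and a form $f$ of degree $d$, such that the zero scheme $V(f,g)$ has fibers of dimension $r$. The ideal
\[
fI_Z+(g_1,\dots,g_{c-1})
\]
defines a new flat family, with support $Z\cup V(f,g)$. This is a {\em basic double link} of $Z$ of type $(d,e)$. A {\em linkage tower} is a diagram
\[
H_0\leftarrow\tilde H_0\xrightarrow{\sigma_0}H_1\leftarrow\tilde H_1\xrightarrow{\sigma_1}H_2\leftarrow\cdots
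\]
in which each $H_j$ is a Hilbert scheme $\Hilb_{\Phi_j}(X)$, the map $\tilde H_j\to H_j$ is a torsor under a vector bundle with $\tilde H_j$ affine, and $\sigma_j$ classifies a family obtained from the universal one by finitely many basic double links.

Let $T_X$ be the motivic $S^1$-spectrum which represents connective $K$-homology of $X$ in weight $r$. It is recalled in \S\ref{sec:Comparison}. For $U$ smooth of pure dimension $u$, one has
\[
\pi_mT_X(U)=\CK'_{2(r+u)+m,\,r+u}(X\times U).
\]
For a numerical polynomial $\Phi$ of degree at most $r$, let $\Omega^\infty_\Phi T_X$ be the part of its infinite loop space on which the fiberwise Hilbert polynomial is $\Phi$.

\begin{mainthm}
There is a linkage tower with $H_0=\Hilb_\Phi(X)$ and homotopy colimit $\Hilb^\infty_\Phi(X)$, such that the fundamental class extends to an isomorphism
\[
\Hilb^\infty_\Phi(X)\cong\Omega^\infty_\Phi T_X
\]
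in the motivic homotopy category $\sH(k)$. For each finitely generated field extension $F$ of $k$, each $m\ge1$ and each base-point, it induces an isomorphism
\[
\colim_j\pi_m\big(H_j(\Delta^\bullet_F)\big)\cong\CK'_{2r+m,r}(X_F).
\]
For $m=0$ the left-hand side is the set of classes with Hilbert polynomial $\Phi$.
\end{mainthm}

The theorem is proved in \S\ref{sec:Hilb}. We deduce there a criterion for connecting subschemes by rational curves (corollary~\ref{cor:Curves}) and a description of higher $K$-groups by subschemes of codimension two (corollary~\ref{cor:Codim2}).

The closest earlier result is that of Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY}, who showed that the Hilbert scheme of points of $\A^\infty$ is a model for algebraic $K$-theory. Here the ambient scheme is fixed and the subschemes may have positive dimension. Our theorem is also a counterpart for subschemes of Lawson's theory of cycle spaces \cite{Lawson}. For connected components, the prototypes are Hartshorne's theorem on $\P^n$ \cite{Hartshorne} and the theorem of Koll\'ar and Tian on curves and algebraic equivalence \cite{KT}. Bachmann and Hopkins \cite{BH} have recently given a homotopy-theoretic model for motivic Eilenberg--Mac Lane spaces at the characteristic, where, as they point out, no model of cycles by schemes is known. For the connective $K$-theory spaces above, Hilbert schemes provide a model by projective schemes.

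The proof has two independent parts. In \S\S\ref{sec:Families}--\ref{sec:Links} we identify the stabilized Hilbert scheme with the $K$-theory of flat families of sheaves. Basic double links go back to Lazarsfeld and Rao \cite{LR}; see also \cite{BM}. We use them to produce an ideal whose syzygies all annihilate a given sheaf, so that the sheaf becomes a quotient of the ideal. The degeneration and group completion arguments in this part follow \cite{Grayson,HJNTY}.

In \S\S\ref{sec:Moving}--\ref{sec:Comparison} we compare equidimensional supports with supports in good position. $K$-theory with equidimensional supports was studied by Walker \cite{Walker} and Friedlander--Suslin \cite{FS}. For cycles, the comparison is due to Suslin \cite{Suslin} in the affine case. It was extended by Friedlander and Voevodsky \cite{FV} using resolution of singularities, and by Kelly \cite{Kelly} after inverting the characteristic. We combine a variant of Suslin's generic endomorphisms of the simplex with the idea of Bloch and Levine \cite{Bloch,TechLoc} of blowing up faces. After a generic move, the flattening modification used in \cite{FV} can be taken to be toric, and no other resolution is needed.

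We do not obtain a range in which a single $H_j$ has the stable homotopy groups. Nor do we extend the comparison of \cite{DL} with algebraic cobordism to positive characteristic.

\smallskip
{\em Notation.} The symbols $k,X,N,n,r,c$ keep their meaning throughout. $\Sm/k$ is the category of smooth quasi-projective $k$-schemes and $\Aff/k$ that of affine $k$-schemes of finite type; $X_S=X\times_kS$. We write $\Delta^m$ for the hyperplane $\sum t_i=1$ in $\A^{m+1}$. For a presheaf $E$ of spaces or spectra, $\Sing E(S)$ is the realization of $E(S\times\Delta^\bullet)$. A map is an {\em $\A^1$-equivalence} if it becomes a sectionwise equivalence after applying $\Sing$. Two families or morphisms over $S$ are {\em homotopic}, written $\sim$, if they are joined by a chain of families or morphisms over $S\times\A^1$. For $W\subset V$ closed, $E^W(V)$ is the homotopy fiber of $E(V)\to E(V\setminus W)$. Presheaves are extended to fields by taking colimits. Over any field, $\CK'_{a,b}(Y)$ means the group $\pi_{a-2b}G_{(b)}(Y)$ of \cite[corollary 5.2, remark 5.7]{DL}.

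\section{Families of sheaves and their $K$-theory}\label{sec:Families}
For $S\in\Aff/k$, let $\sM_r(S)$ be the exact category of $S$-flat coherent sheaves on $X_S$ whose fibers have dimension at most $r$. Let $C(S)$ be its groupoid of objects and $K_r(S)$ its $K$-theory space. A subscript $\Phi$ denotes the part with Hilbert polynomial $\Phi$.

Given an admissible filtration $0=\sF_0\subset\sF_1\subset\dots\subset\sF_l=\sF$ in $\sM_r(S)$, the Rees module $\sum_it^i\sF_i[t]\subset\sF[t]$ is a filtered object of $\sM_r(S\times\A^1)$. It restricts to $\sF$ at $t=1$ and to the associated graded sheaf at $t=0$. Thus
\begin{equation}\label{eqn:Rees}
\sF\sim\textstyle\bigoplus_i\sF_i/\sF_{i-1},
\end{equation}
by a homotopy which is natural in the filtered sheaf and in $S$.

We call a sequence $g=(g_1,\dots,g_c)$, with $g_i\in H^0(X_S,\sO(d_i))$ and $d_i\ge1$, {\em regular} if $V(g)\to S$ has fibers of dimension at most $r$. Since $X$ is Cohen--Macaulay, $V(g)$ is then flat over $S$ and the Koszul complex of $g$ is a resolution of $\sO_{V(g)}$. We fix a regular sequence of linear forms $\ell_1,\dots,\ell_c$ over $k$, with zero scheme $\Lambda$. A {\em standard sheaf} is a finite direct sum of sheaves $\sO_\Lambda(b)$, $b\in\Z$.

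\begin{lem}\label{lem:Regular} Take $S\in\Aff/k$.\\
1. Let $\fa\subset\sO_{X_S}$ be an ideal whose zero scheme has fibers of dimension at most $r$. For all sufficiently large $d_1,\dots,d_c$ there is a regular sequence with $g_i\in H^0(X_S,\fa(d_i))$.\\
2. If $g$ is a regular sequence with all $d_i>\dim S$, then
\[
\sO_{V(g)}\sim\bigoplus_{0\le a_i<d_i}\sO_\Lambda(-a_1-\dots-a_c).
\]
\end{lem}

\begin{proof} We use the fact that the forms of degree $a$ span a space of dimension at least $a+1$ on any projective variety of positive dimension.

For (1), choose $d_0$ and a finite-dimensional $k$-space $E$ of sections generating $\fa(d_0)$, and suppose that all $d_i\ge d_0+\dim S$. Assume that $g_1,\dots,g_{i-1}$ have been chosen so that their zero scheme has fibers of dimension $n-i+1>r$. Let $\mathbb V$ be the affine space associated to $E\otimes H^0(\P^N,\sO(d_i-d_0))$. No irreducible component of a geometric fiber of $V(g_1,\dots,g_{i-1})$ is contained in $V(\fa)$. The elements of $\mathbb V$ vanishing on such a component therefore form a subspace of codimension greater than $\dim S$. So the closed subset of $S\times\mathbb V$ where the fiber dimension fails to drop has dimension less than $\dim\mathbb V$, and we take for $g_i$ a general $k$-point of $\mathbb V$.

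For (2), let $\mathbb V$ be the affine space associated to $\bigoplus_iH^0(X,\sO(d_i))$. By the same count, the non-regular sequences form a closed subset $B$ of codimension at least $\min d_i+1>\dim S+1$. The set of $(s,t,g')\in S\times\G_m\times\mathbb V$ with $(1-t)g(s)+tg'\in B$ has dimension less than $\dim\mathbb V$. Hence $(1-t)g+tg'$ is regular over $S\times\A^1$ for general $g'\in\mathbb V(k)$. This applies equally to the sequence $(\ell_i^{d_i})$, so $\sO_{V(g)}\sim\sO_X/(\ell_1^{d_1},\dots,\ell_c^{d_c})$. Filter the latter sheaf by monomials in the $\ell_i$ and apply \eqref{eqn:Rees}.
\end{proof}

\begin{prop}\label{prop:GroupCompletion} Let $\sB_0,\sB_1,\dots$ be standard sheaves such that each $\sO_\Lambda(b)$ occurs in infinitely many of them. Then
\[
\hocolim\big(C\xrightarrow{\oplus\sB_0}C\xrightarrow{\oplus\sB_1}\cdots\big)
\]
is $\A^1$-equivalent to $K_r$, by a map which sends $\sF$ in the $j$th term to $[\sF]-\sum_{i<j}[\sB_i]$.
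\end{prop}

\begin{proof} By \eqref{eqn:Rees}, the map from the bar construction of $(C,\oplus)$ to the $S_\bullet$-construction of $\sM_r$ is an $\A^1$-equivalence in each simplicial degree. Thus $\Sing K_r$ is the group completion of the presheaf of $E_\infty$-monoids $M=\Sing C$.

Take $\sF\in C(S)$. By lemma~\ref{lem:Regular}(1), $\sF$ is a quotient of some $\sO_{V(g)}(-a)^{\oplus l}$, with $g$ a regular sequence of large degrees. The kernel $\sF'$ is in $C(S)$. By \eqref{eqn:Rees} and lemma~\ref{lem:Regular}(2), $\sF\oplus\sF'$ is homotopic to a standard sheaf. The group completion of $M$ is therefore obtained by inverting the objects $\sO_\Lambda(b)$.

If $x$ is a point of an $E_\infty$-monoid $M$ and the cyclic permutation of $x^{\oplus3}$ is homotopic to the identity, then $M[x^{-1}]$ is the mapping telescope of $x$ \cite[proposition 5.1]{BEHKSY}. This holds for $x=\sO_\Lambda(b)$, since the cyclic permutation matrix is a product of elementary matrices. The group completion is thus the tensor product over $M$ of these telescopes. This is a colimit of copies of $M$ over the poset $\bigoplus_{b\in\Z}\mathbb N$, in which the partial sums of the $\sB_i$ form a cofinal chain.
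\end{proof}

For a closed subset $Y\subset\P^N$ and $U\in\Sm/k$, we define the connective spectrum
\[
E_Y(U):=\hocolim_WK^W(\P^N\times U),
\]
where $W$ runs over the closed subsets of $Y\times U$ whose fibers over $U$ have dimension at most $r$. This is a presheaf on $\Sm/k$.

\begin{prop}\label{prop:Supports} There is a natural equivalence $K_r(U)\to\Omega^\infty E_X(U)$ for smooth affine $U$.
\end{prop}

\begin{proof} An object of $\sM_r(U)$ is a perfect complex on $\P^N\times U$, and by flatness its pull-back along any $U'\to U$ is the derived pull-back. This defines the natural map. By localization and d\'evissage \cite[\S5]{Quillen}, $E_X(U)$ is the $K$-theory of the abelian category of all coherent sheaves on $X_U$ with fibers of dimension at most $r$. By lemma~\ref{lem:Regular}(1), each such sheaf is a quotient of an object of $\sM_r(U)$. As $U$ is regular, the syzygies of order $\dim U$ and higher are flat over $U$. Now apply the resolution theorem \cite[\S4]{Quillen}.
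\end{proof}

\section{Basic double links}\label{sec:Links}
Let $J\subset\sO_{X_S}$ be an ideal with $\sO/J\in C(S)$; the unit ideal is allowed. Let $(f,g)=(f,g_1,\dots,g_{c-1})$ be a regular sequence of degrees $(d,e,\dots,e)$ with $g_i\in H^0(J(e))$, and set $J^+=fJ+(g)$. Since $f$ is a non-zero divisor modulo $(g)\subset J$, we have the exact sequence
\begin{equation}\label{eqn:Link}
0\to(\sO/J)(-d)\xrightarrow{f}\sO/J^+\to\sO_{V(f,g)}\to0.
\end{equation}
Thus $\sO/J^+$ is in $C(S)$, and the construction commutes with base change.

A {\em split bundle} will mean a finite direct sum of sheaves $\sO_X(b)$. The next result turns a family of sheaves into a family of subschemes. It is the only place where we use that $c\ge2$.

\begin{prop}\label{prop:Lift} Take $S\in\Aff/k$, $\sF\in C(S)$, a split bundle $V'$, a surjection $\rho:(\sO\oplus V')_S\to\sF$ and an integer $B\ge0$. There are a flat family of subschemes $Z'\subset X_S$, an integer $D\ge0$ and a standard sheaf $\sA$ with the following properties.\\
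1. $\sO_{Z'}\sim\sF(-D)\oplus\sA$.\\
2. $\sA(D)$ contains the summand $\sO_\Lambda(b)$ for all $|b|\le B$.\\
3. Let $T\to S$ be a morphism over which $\rho$ vanishes on $V'$, so that $\sF_T=\sO_Z$ for a subscheme $Z\subset X_T$. Then $Z'_T$ is obtained from $Z$ by a sequence of basic double links, whose types do not depend on $T$.
\end{prop}

\begin{proof} Let $\fa$ be the annihilator of $\sF$. We construct a sequence of triples $(J,D,\phi)$, with $J$ an ideal as above and $\phi:J\to\sF(-D)$ a homomorphism. We start with $J=\sO$, $D=0$ and $\phi=\rho|_{\sO}$.

Given $(J,D,\phi)$ and any large $d$ and $e$, lemma~\ref{lem:Regular}(1) gives a regular sequence $(f,g)$ of degrees $(d,e,\dots,e)$ in the ideal $\fa J$. We claim that for {\em every} section $s$ of $\sF(e-d-D)$, the formula
\begin{equation}\label{eqn:Extend}
\phi^+\Big(fa+\sum_ib_ig_i\Big)=\phi(a)+b_1s,\qquad a\in J(-d),\ b_i\in\sO(-e),
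\end{equation}
defines a homomorphism $\phi^+:J^+\to\sF(-D-d)$. Indeed, suppose that $fa+\sum b_ig_i=0$ locally. By exactness of the Koszul complex, $a$ and $b_1$ lie in the ideal $(f,g)\subset\fa J$. Hence $\phi(a)=0$ and $b_1s=0$. The next triple is $(J^+,D+d,\phi^+)$. Up to twist, the image of $\phi^+$ is generated by $s$ and the image of $\phi$.

The restriction of $\rho$ to $V'$ is given by finitely many sections $s_i$ of twists $\sF(a_i)$. Let $X_0,\dots,X_N$ be the coordinates of $\P^N$. We carry out one step with $s=0$, $d\ge B$ and $e>d+B$. We then carry out one step for each pair $(i,l)$, taking $e\ge d+D+a_i$ and
\[
s=X_l^{\,e-d-D-a_i}s_i.
\]
At every step we take $d,e>\dim S$. In the final triple $\phi$ is surjective. Let $Z'$ be defined by its kernel. We have the exact sequence
\[
0\to\sF(-D)\to\sO_{Z'}\to\sO/J\to0,
\]
so $Z'$ is flat. By \eqref{eqn:Link}, $\sO/J$ is an iterated extension of twists of the sheaves $\sO_{V(f,g)}$. Now (1) follows from \eqref{eqn:Rees} and lemma~\ref{lem:Regular}(2). The first step contributes to $\sA(D)$ the sheaves $\sO_\Lambda(d-a)$ for $0\le a<e$, which gives (2).

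By flatness, all the ideals $J$ and the ideal of $Z'$ commute with base change to $T$. Over $T$, all the sections $s$ vanish. At each step $\phi(g_i)=0$, and \eqref{eqn:Extend} shows that
\[
\ker\phi^+_T=f\cdot\ker\phi_T+(g).
\]
At the start, $\ker\phi_T=I_Z$. This proves (3).
\end{proof}

For split bundles $V,V''$ we embed $\Quot_\Phi(V)$ in $\Quot_\Phi(V\oplus V'')$ by extending a surjection by zero. These schemes are projective, and $\Quot_\Phi(\sO)=\Hilb_\Phi(X)$.

\begin{lem}\label{lem:Quot} Take $S\in\Aff/k$. If the quotient sheaves of two morphisms $S\to\Quot_\Phi(V)$ are homotopic, then the morphisms become homotopic in $\Quot_\Phi(V\oplus V'')$ for some split bundle $V''$.
\end{lem}

\begin{proof} After enlarging $V$, each of the finitely many sheaves over $S\times\A^1$ in the homotopy is a quotient of $V$. It remains to connect two surjections $\rho,\rho':V_S\to\sF$ onto the same sheaf. In $\Quot_\Phi(V\oplus V)$ we have the linear homotopies $(\rho,0)\sim(\rho,\rho')\sim(\rho',\rho')\sim(\rho',0)$.
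\end{proof}

\begin{thm}\label{thm:Tower} There is a linkage tower with $H_0=\Hilb_\Phi(X)$ whose homotopy colimit is $\A^1$-equivalent to $K_{r,\Phi}$ as a presheaf on $\Aff/k$. The equivalence restricts to $Z\mapsto[\sO_Z]$ on $H_0$.
\end{thm}

\begin{proof} $\Sing$ commutes with homotopy colimits, and every presheaf is a homotopy colimit of representable ones. So a map $E\to E'$ is an $\A^1$-equivalence if its base change along every $S\to E'$, $S\in\Aff/k$, is one. In particular, torsors under vector bundles are $\A^1$-equivalences.

{\em Step 1: the tower.} We construct polynomials $\Phi_j$, split bundles $V_j=\sO\oplus V'_j$ and integers $D_j$, starting with $\Phi_0=\Phi$ and $V_0=\sO$. Write $D_{<j}=\sum_{i<j}D_i$, $H_j=\Hilb_{\Phi_j}(X)$ and $Q_j=\Quot_{\Phi_j}(V_j)$, and let $\iota_j:H_j\to Q_j$ be the closed immersion.

By Jouanolou's trick there is a torsor $p_j:\tilde Q_j\to Q_j$ under a vector bundle with $\tilde Q_j$ affine. Apply proposition~\ref{prop:Lift} to the universal quotient over $\tilde Q_j$, with $B=j+D_{<j}$. We obtain $D_j$, a standard sheaf $\sA_j$ and a morphism $\gamma_j:\tilde Q_j\to H_{j+1}$. Here $\Phi_{j+1}$ is determined by requiring that
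\[
\tau_j(\sF):=\sF(-D_j)\oplus\sA_j
\]
map $C_{\Phi_j}$ to $C_{\Phi_{j+1}}$. Let $\tilde H_j=p_j^{-1}(H_j)$ and let $\sigma_j$ be the restriction of $\gamma_j$. By proposition~\ref{prop:Lift}(3), $\sigma_j$ is a composite of basic double links.

Fix a surjection $\epsilon_j:U_j\to\sA_j$ from a split bundle and set
\[
V_{j+1}=\sO\oplus V_j(-D_j)\oplus U_j\oplus U'_j,
\]
with $U'_j$ still to be chosen. Lift $\tau_j$ to $\mu_j:Q_j\to Q_{j+1}$ by $\mu_j(\rho)=(0,\rho,\epsilon_j,0)$. By proposition~\ref{prop:Lift}(1) and lemma~\ref{lem:Quot}, we can choose the split bundle $U'_j$ so that
\begin{equation}\label{eqn:Ladder}
\iota_{j+1}\circ\gamma_j\sim\mu_j\circ p_j.
\end{equation}
We also require that $U'_j(D_{<j+1})$ contain the summand $\sO(b)$ for all $|b|\le j$.

{\em Step 2: from subschemes to quotients.} After applying $\Sing$ and inverting the $p_j$, the maps $\iota_j$ and $\gamma_j$ form a sequence $H_0\to Q_0\to H_1\to Q_1\to\cdots$. The homotopy colimit of a sequence depends only on the homotopy classes of its maps. By \eqref{eqn:Ladder}, the homotopy colimit of the linkage tower is therefore $\A^1$-equivalent to $\hocolim(Q_j,\mu_j)$.

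{\em Step 3: from quotients to sheaves.} We show that
\[
\hocolim(Q_j,\mu_j)\to\hocolim(C_{\Phi_j},\tau_j)
\]
is an $\A^1$-equivalence. Take $\sF\in C_{\Phi_i}(S)$, with images $\sF_j\in C_{\Phi_j}(S)$ for $j\ge i$. The base change to $S$ is $\hocolim R_j$, where $R_j$ is the presheaf over $S$ of surjections $V_j\to\sF_j$.

Fix $j$. For $l>j$, the sheaf $\sF_l$ is the direct sum of $\sG=\sF_j(D_{<j}-D_{<l})$ and a standard sheaf. Let $U\subset V_l$ be the summand coming from $U'_j,\dots,U'_{l-1}$. By the last requirement in step 1, there is a surjection $u:U_S\to\sG$ if $l$ is large. The image of $\rho\in R_j$ in $R_l$ is given by $\rho$ on the summand coming from $V_j$ and by zero on $U$. On the other summands it is a fixed map onto the standard sheaf. The linear homotopies $(\rho,0)\sim(\rho,u)\sim(0,u)$ show that $R_j\to R_l$ is homotopic over $S$ to a map that factors through a section $S\to R_l$. Hence $\hocolim R_j\to S$ is an $\A^1$-equivalence.

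Finally, twist the $j$th term of $(C_{\Phi_j},\tau_j)$ by $\sO(D_{<j})$. The map $\tau_j$ becomes direct sum with $\sB_j=\sA_j(D_{<j+1})$, which contains $\sO_\Lambda(b)$ for all $|b|\le j$. We conclude by proposition~\ref{prop:GroupCompletion}.
\end{proof}

\section{A moving lemma}\label{sec:Moving}
In this section we work over an infinite field $F$. Let $\A^N\subset\P^N$ be the chart $X_0\ne0$. A closed subset $W\subset\A^N\times U$ is {\em equidimensional} if its fibers over $U$ have dimension at most $r$. It is {\em projectively equidimensional} if the same holds for its closure in $\P^N\times U$. Both conditions are preserved by base change. A closed subset $W\subset\A^N\times\Delta^m$ is in {\em good position} if its part over each face of dimension $a$ has dimension at most $r+a$.

\begin{definition}\label{def:Toric} Let $U$ be $\Delta^m$, $\Delta^m\times\G_m$ or $\Delta^m\times\A^1$, and let $\lambda$ be the coordinate on the second factor. A closed subset $W\subset\A^N\times U$ is {\em toric} if there is a finite set of pairs of monomials in the $t_i$ and $\lambda$ with the following property: if $T\to U$ is of finite type and each pair generates a locally principal ideal on $T$, then $W_T$ is projectively equidimensional. The zero ideal counts as principal.
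\end{definition}

Taking for $T$ the closed points of $U$, we see that a toric subset is equidimensional. Its restrictions to the faces and to $\lambda=0,1$ are again toric.

For polynomials $P=(P_0,\dots,P_m)$ of degree at most $d$ on $\A^N$, define
\[
h:\A^N\times\Delta^m\times\A^1\to\A^N\times\Delta^m,\qquad h(x,t,\lambda)=(x,u),
\]
by the formula
\begin{equation}\label{eqn:Move}
u_i=t_i\Big(1+\lambda\big(P_i(x)-\textstyle\sum_jt_jP_j(x)\big)\Big).
\end{equation}
This is the identity at $\lambda=0$. It preserves each face, and is given there by the same formula.

\begin{prop}\label{prop:Moving} Let $W\subset\A^N\times\Delta^m$ be in good position and let $d\ge2m+1$. For all $P$ in a dense open set, the following hold.\\
1. $h^{-1}(W)$ is toric over $\Delta^m\times\G_m$.\\
2. If $W$ is projectively equidimensional, then $h^{-1}(W)$ is toric over $\Delta^m\times\A^1$.
\end{prop}

\begin{proof} {\em Step 1: the choice of $P$ and of the monomials.} We make the following construction for each triple consisting of a chart $O=\{X_l\ne0\}$ of $\P^N$, a face of $\Delta^m$, and a vertex of this face. To simplify the notation, we restrict $W$ and $P$ to the face and renumber, so that the face is $\Delta^m$ and the vertex has index $0$.

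Let $s=X_0/X_l$ and $p_i=s^dP_i$. As $P_i$ varies, $p_i$ runs through all polynomials of degree at most $d$ on $O$. Let $W^\sharp\subset\P^N\times\P^{m+1}$ be the closure of the image of $W\cap(O\times\Delta^m)$ under
\[
(x,u)\mapsto(x;\,s^d,s^du_1,\dots,s^du_m)\in O\times\A^{m+1}.
\]
It has dimension at most $r+m$. The torus $\G_m^{m+1}$ acts on $\A^{m+1}\subset\P^{m+1}$. Let $B$ be the closure of the orbit of $W^\sharp$ in the Hilbert scheme of $\P^N\times\P^{m+1}$. Then $\dim B\le m+1$, and each geometric point $b$ of $B$ corresponds to a subscheme $W^\sharp_b$ of dimension at most $r+m$. None of this depends on $P$.

The Hilbert scheme embeds equivariantly in a projective space with diagonal action. In such an embedding, the orbit map is $g\mapsto[c_\alpha g^\alpha]_\alpha$ for finitely many characters $g^\alpha$ and constants $c_\alpha$. Substitute
\begin{equation}\label{eqn:Torus}
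g=\big(\lambda^{-1},(\lambda t_1)^{-1},\dots,(\lambda t_m)^{-1}\big),
\end{equation}
and write each ratio $g^\alpha/g^{\alpha'}$ as a quotient of two monomials. These are the pairs of monomials that we use in definition~\ref{def:Toric}.

For a geometric point $(b,t)$ of $B\times\Delta^m$ with $t_0\ne0$, let $\Sigma(P,b,t)$ be the constructible set of those $y\in O$ for which there is $v\in\A^{m+1}$ with
\begin{equation}\label{eqn:Limit}
(y,v)\in W^\sharp_b,\qquad p_i(y)-\sum_{j=0}^mt_jp_j(y)=v_i-v_0\quad(1\le i\le m).
\end{equation}
We claim that for general $P$, {\em all} the sets $\Sigma(P,b,t)$ have dimension at most $r$.

Let $\nu=2m+2$. Consider the scheme parametrizing $P$, $b$, $t$, and $\nu$ solutions $(y,v)$ of \eqref{eqn:Limit} with distinct points $y$. As $\nu\le d+1$, polynomials of degree at most $d$ take arbitrary values at $\nu$ distinct points. The linear forms $p_i-\sum t_jp_j$, $1\le i\le m$, are independent, because their coefficient matrix with respect to $p_1,\dots,p_m$ has determinant $t_0$. When all the other data are fixed, the equations thus impose $\nu m$ independent conditions on $P$. It follows that the fiber of our scheme over a general $P$ has dimension at most
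\[
(2m+1)+\nu(r+m)-\nu m<\nu(r+1).
\]
If some $\Sigma(P,b,t)$ had dimension greater than $r$, this fiber would have dimension at least $\nu(r+1)$. This proves the claim. We choose $P$ so that the claim holds for each of the finitely many triples.

{\em Step 2: the fibers of the closure.} Let $T\to\Delta^m\times\A^1$ be a morphism of finite type on which all our pairs generate locally principal ideals, and take $z\in T$. For each pair, one member is a multiple of the other in $\sO_{T,z}$; fix such a multiplier. Let $y$ be a point over $z$ in the closure of $h^{-1}(W)_T$. There is a valuation ring $(R,\fm)$ and a morphism $\Spec R\to\P^N\times T$ which sends the closed point to $y$ and the generic point into $h^{-1}(W)_T$. We regard $t_i,\lambda$ as elements of $R$, and $(x,u)=h(x,t,\lambda)$ as a point of $W$ over the fraction field.

Choose a chart $O$ containing $y$, so that $s$ and the $p_i$ lie in $R$, with $s\ne0$. Choose the face spanned by the indices $i$ with $t_i\ne0$ in $R$, and a vertex for which $t_i$ is a unit. We use the notation of step 1 for this triple. There are two cases.

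Suppose that $\lambda/s^d\notin\fm$. Set $v_0=s^d/\lambda\in R$ and $v_i=s^du_i/(\lambda t_i)$ for $i\ge1$. By \eqref{eqn:Move},
\[
v_i-v_0=p_i-\textstyle\sum_jt_jp_j,
\]
so all $v_i$ are in $R$. The point $(x,v)$ lies on $g\cdot W^\sharp$, with $g$ as in \eqref{eqn:Torus}. Its reduction therefore satisfies \eqref{eqn:Limit}, where $b$ is the reduction of the point $g\cdot W^\sharp$ of $B$. Now $b$ is determined by the reductions in $\P^1$ of the ratios $g^\alpha/g^{\alpha'}$. These are given by the values at $z$ of the fixed multipliers. So $b$ is a point of $B$ over the residue field of $z$ which depends only on $z$ and the triple, and $y$ lies in $\Sigma(P,b,t(z))$.

Suppose that $\lambda/s^d\in\fm$. Then $\lambda\in\fm$, so this case does not occur if $T$ maps to $\Delta^m\times\G_m$. All $\lambda P_i(x)$ are in $\fm$, hence $u\equiv t$ modulo $\fm$. Thus $y$ lies in the fiber over $t(z)$ of the closure of $W$.

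In the situation of (1) or (2), the fiber over $z$ is therefore covered by finitely many sets of dimension at most $r$.
\end{proof}

\section{The comparison map}\label{sec:Comparison}
Let $q=N-r$, and let $f_qK\to K$ be the $q$-effective cover of $K$-theory in $\SH_{S^1}(k)$. For $Y\subset\P^N$ closed, define
\[
T_Y(U):=(f_qK)^{Y\times U}(\P^N\times U).
\]
If $V$ is smooth and $W\subset V$ has codimension at least $q$, then $V/(V\setminus W)$ is $q$-effective, by purity applied to a smooth stratification of $W$. Hence
\begin{equation}\label{eqn:Effective}
(f_qK)^W(V)\xrightarrow{\ \sim\ }K^W(V).
\end{equation}
Inverting \eqref{eqn:Effective} and enlarging supports gives a map of presheaves $E_Y\to T_Y$.

We recall two theorems of Levine. For a motivic $S^1$-spectrum $E$, let $E^{(q)}$ be the homotopy coniveau spectrum, formed from supports of codimension at least $q$ on each face. Then $E^{(q)}\to E$ is the $q$-effective cover \cite[theorem 7.1.1]{LevineHC}. Secondly, the spectra $G_{(r)}$ form a fiber sequence for a closed subscheme and its complement \cite[corollary 8.12]{TechLoc}, \cite[theorem 5.1]{DL}. Apply the first theorem to $E=f_qK$. For $V=\A^N$ or $\P^N$, $Y\subset V$ closed and $F/k$ finitely generated, we find that \eqref{eqn:Effective} induces an equivalence
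\begin{equation}\label{eqn:Levine}
G_{(r)}(Y_F)=\Big|\hocolim_WK^W(V_F\times\Delta^\bullet)\Big|\xrightarrow{\ \sim\ }(f_qK)^{Y_F}(V_F),
\end{equation}
where $W\subset Y_F\times\Delta^\bullet$ is in good position. The same holds with a smooth scheme in place of $\Spec F$. This gives the homotopy groups of $T_X$ stated in the introduction.

We say that an additive presheaf of abelian groups on $\Sm/k$ has {\em flat transfers} if it is functorial for isomorphism classes of spans $U'\leftarrow T\to U$ with $T$ finite and flat over $U'$.

\begin{lem}\label{lem:Transfers} Let $E$ be a presheaf of connective spectra whose homotopy presheaves have flat transfers. Then the Nisnevich sheafification of $\Sing E$ is the motivic localization of $E$. In particular, the latter has value $\Sing E(F)$ on a field $F$.
\end{lem}

\begin{proof} A framed correspondence has an underlying finite flat span (see \cite{EHKSY}), and the suspension correspondence has the identity as its span. A presheaf with flat transfers is thus an additive stable presheaf with framed transfers. Over an infinite perfect field, the Nisnevich sheaf associated to a homotopy invariant presheaf of this kind is strictly homotopy invariant (\cite[theorem 1.1]{GP}, and \cite{DP} in characteristic two). Applied to the homology presheaves of $A(-\times\Delta^\bullet)$, this proves the lemma for an Eilenberg--Mac Lane presheaf $HA$. The general case follows from the Postnikov tower of $E$, since $\Sing$ preserves connectivity and smooth schemes have finite Nisnevich cohomological dimension.
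\end{proof}

Let $D$ be a simple normal crossing divisor on $U\in\Sm/k$. A {\em toric modification} $\tilde U\to U$ is a sequence of blow-ups, each along the intersection of two components of the preimage of $D$. Any finite set of ideals generated by monomials in the components of $D$ becomes locally principal on a toric modification \cite{Goward}. Applying this to the successive centers, we see that any two toric modifications are dominated by a third.

Let $D_0\subset D$ be a union of components such that the remaining components are pairwise disjoint. We write $U/D_0$ for the quotient of the sheaf $U$ by the union of the subsheaves represented by the components of $D_0$.

\begin{lem}\label{lem:Blowup} Let $\tilde U\to U$ be a toric modification and let $\tilde D_0$ be the preimage of $D_0$. Then $\tilde U/\tilde D_0\to U/D_0$ is an isomorphism in $\SH_{S^1}(k)$.
\end{lem}

\begin{proof} It suffices to treat one blow-up $\pi$. By the assumption on $D_0$, its center $Z$ lies in a component of $D_0$. Let $V$ be $U$ or an intersection of components of $D_0$. Then $V\cap Z$ is smooth. As a sheaf on $\Sm/k$, the quotient $\pi^{-1}V/\pi^{-1}(V\cap Z)$ is the blow-up of $V$ along $V\cap Z$ modulo its exceptional divisor. Its map to $V/(V\cap Z)$ is a stable isomorphism by \cite[\S3, proposition 2.29, remark 2.30]{MV}. A finite union of subsheaves is the homotopy colimit of their intersections. Hence $\tilde D_0/\pi^{-1}Z\to D_0/Z$ is a stable isomorphism, as is $\tilde U/\pi^{-1}Z\to U/Z$. Now pass to cofibers.
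\end{proof}

\begin{thm}\label{thm:Comparison} Let $Y\subset\P^N$ be any closed subset. Then $\Sing E_Y(F)\to T_Y(F)$ is an equivalence for every finitely generated field $F/k$, and $T_Y$ is the Nisnevich sheafification of $\Sing E_Y$.
\end{thm}

\begin{proof} Pull-back and finite flat push-forward of perfect complexes give flat transfers on the presheaves $\pi_iE_Y$. Equivalences of motivic $S^1$-spectra are detected on fields \cite{Morel}. By lemma~\ref{lem:Transfers}, the second assertion therefore follows from the first.

We use induction on $\dim Y$. Choose coordinates so that $Y'=Y\cap\{X_0=0\}$ has smaller dimension, and let $Y^\circ=Y\cap\A^N$. The cofiber of $E_{Y'}(U)\to E_Y(U)$ is the homotopy colimit of the $K^W(\A^N\times U)$ over projectively equidimensional $W\subset Y^\circ\times U$. The cofiber of $T_{Y'}(F)\to T_Y(F)$ is computed by \eqref{eqn:Levine} for $Y^\circ\subset\A^N$.

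Fix $F$ and $i\ge0$. For $U\in\Sm/k$, let $A'(U)$ and $A(U)$ be the colimits of the groups $K_i^W(\A^N_F\times U)$ over projectively equidimensional, respectively equidimensional, subsets $W\subset Y^\circ_F\times U$. These presheaves have flat transfers. Let $A^{\rm gd}_m$ be the corresponding colimit for $U=\Delta^m$ and $W$ in good position. By the spectral sequence of a simplicial spectrum, it suffices to show that the composite
\begin{equation}\label{eqn:Complexes}
A'(\Delta^\bullet)\to A(\Delta^\bullet)\to A^{\rm gd}_\bullet
\end{equation}
is a quasi-isomorphism.

Write $[-,A']$ for morphisms to $HA'$ in $\SH_{S^1}(k)$. The tautological simplex gives an equivalence from $S^m$ to $\Delta^m/\partial\Delta^m$, so lemma~\ref{lem:Transfers} yields
\[
H_m\big(A'(\Delta^\bullet)\big)\cong[\Delta^m/\partial\Delta^m,A'].
\]
An element of $A'(\Delta^m)$ with zero faces corresponds to the map of sheaves that it defines. The same holds for $A$.

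{\em Step 1: classes with toric support.} Let $(U,D)$ be $\Delta^m$ with its facets, or $\Delta^m\times\A^1$ with the divisors $t_j=0$, $\lambda=0$ and $\lambda=1$. Take $D_0\subset D$ as above. Let $W\subset Y^\circ_F\times U$ be toric, and let $a\in K_i^W(\A^N_F\times U)$ restrict to zero over each component of $D_0$. There is a toric modification $\tilde U$ over which $W$ is projectively equidimensional. The pull-back of $a$ lies in $A'(\tilde U)$ and vanishes on each component of $\tilde D_0$. By lemma~\ref{lem:Blowup}, it defines a class
\[
\langle a\rangle\in[U/D_0,A'].
\]
This class is independent of $\tilde U$, as two choices are dominated by a third. It is unchanged if $W$ is enlarged to another toric subset. Its image in $[U/D_0,A]$ is the class of $a$. If $W$ is projectively equidimensional, then $\langle a\rangle$ is itself the class of $a$. Finally, $\langle-\rangle$ commutes with restriction to a component of $D$ not in $D_0$, because the strict transform of such a component is a toric modification of it.

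{\em Step 2: surjectivity.} A class in $H_m(A^{\rm gd}_\bullet)$ is represented by some $a\in K_i^W(\A^N_F\times\Delta^m)$ with $W$ in good position and with zero faces. After adding to $W$ suitable supports lying over the facets, the faces of $a$ vanish already with support in $W$. Choose $h$ as in proposition~\ref{prop:Moving}, and let $h_1$ be its restriction to $\lambda=1$.

The set $h^{-1}(W)$ is in good position on each simplex of the standard triangulation of $\Delta^m\times\A^1$. Indeed, it is equidimensional over $\lambda\ne0$, and the intersection of an $l$-dimensional simplex with $\lambda=0$ lies in a face of $\Delta^m$ of dimension at most $l$. The class $h^*a$ vanishes over each divisor $t_j=0$. The prism operator therefore shows that $a$ and $h_1^*a$ are homologous in $A^{\rm gd}_\bullet$. The support of $h_1^*a$ is toric, and $\langle h_1^*a\rangle\in H_m(A'(\Delta^\bullet))$ maps to the given class.

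{\em Step 3: injectivity.} Let $a\in K_i^{W'}(\A^N_F\times\Delta^m)$ have zero faces, with $W'$ projectively equidimensional. Suppose that $a$ is a boundary in $A^{\rm gd}_\bullet$. Then there is $b\in K_i^W(\A^N_F\times\Delta^{m+1})$, with $W$ in good position and containing $W'$ over the last facet, such that $b$ restricts to $a$ on this facet and to zero on the others. Take $d\ge2m+3$, and choose $P_0,\dots,P_{m+1}$ so that proposition~\ref{prop:Moving} applies both to $W$ and to $W'$.

Let $D_0\subset\Delta^{m+1}$ be the union of all facets but the last. The class $\langle h_1^*b\rangle$ lies in $[\Delta^{m+1}/D_0,A']$, which is zero because the horn $D_0$ is contractible. Restricting to the last facet gives $\langle h_1^*a\rangle=0$.

By proposition~\ref{prop:Moving}(2), $h^*a$ has toric support over all of $\Delta^m\times\A^1$. It defines a class in $[\Delta^m\times\A^1/\partial\Delta^m\times\A^1,A']$, whose restrictions to $\lambda=0$ and $\lambda=1$ agree. Hence $\langle a\rangle=\langle h_1^*a\rangle=0$, that is, $a$ is zero in $H_m(A'(\Delta^\bullet))$. So \eqref{eqn:Complexes} is a quasi-isomorphism.
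\end{proof}

\section{Hilbert schemes and fundamental classes}\label{sec:Hilb}

\begin{proof}[Proof of the main theorem] Take the linkage tower of theorem~\ref{thm:Tower}. On connective spectra, $\Omega^\infty$ commutes with realization. By proposition~\ref{prop:Supports}, we thus have equivalences of presheaves on smooth affine schemes
\[
\Sing\Hilb^\infty_\Phi(X)\simeq\Sing K_{r,\Phi}\simeq\Omega^\infty_\Phi\Sing E_X.
\]
By theorem~\ref{thm:Comparison}, the Nisnevich sheafification of the last term is $\Omega^\infty_\Phi T_X$, and the two agree on fields. This proves both assertions. On $H_0$, the resulting map sends $Z$ to the class of $\sO_Z$ with support in $Z$. Under \eqref{eqn:Levine}, this is the fundamental class.
\end{proof}

Our first consequence does not refer to the choice of a tower. For $X=\P^n$, the class $[Z]_{CK}$ carries the same information as the Hilbert polynomial, and by Hartshorne's theorem \cite{Hartshorne} no links are needed.

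\begin{cor}\label{cor:Curves} Let $Z,Z'\subset X$ be closed subschemes of dimension at most $r$. The following are equivalent.\\
1. $[Z]_{CK}=[Z']_{CK}$ in $\CK'_{2r,r}(X)$.\\
2. There are sequences of basic double links of the same types, starting from $Z$ and from $Z'$, whose end results are joined by a chain of morphisms $\P^1_k\to\Hilb(X)$.
\end{cor}

\begin{proof} Assume (1). Then $Z$ and $Z'$ have the same Hilbert polynomial $\Phi$. A $k$-point of $H_j$ lifts to $\tilde H_j$, so we can follow both subschemes up the tower. By the case $m=0$ of the main theorem, their images in some $H_j$ are joined by a chain of affine lines. These extend to $\P^1$, as $H_j$ is projective.

Conversely, the fundamental class is constant in a flat family over $\P^1$. By \eqref{eqn:Link}, a link of type $(d,e)$ twists the class by $\sO(-d)$ and adds the class of $\sO_{V(f,g)}$. By lemma~\ref{lem:Regular}(2) with $S=\Spec k$, this last class depends only on $(d,e)$. So links of a given type act on $\CK'_{2r,r}(X)$ by one and the same bijection, and (2) implies (1).
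\end{proof}

\begin{cor}\label{cor:Codim2} Let $X$ be smooth and projective of pure dimension $n\ge2$, and take $r=n-2$. Then
\[
\colim_j\pi_m\big(H_j(\Delta^\bullet_k)\big)\cong
\begin{cases}
K_m(X)&\text{for }m\ge2,\\
\ker\big(K_1(X)\to\sO(X)^\times\big)&\text{for }m=1.
\end{cases}
\]
\end{cor}

\begin{proof} The left-hand side is $\CK'_{2r+m,r}(X)=\pi_m(f_2K)(X)$. The slices of $K$ in weights $0$ and $1$ represent $\Z$ and $\Z(1)[2]$ \cite{LevineHC}. The cofiber of $(f_2K)(X)\to K(X)$ therefore has $\pi_1=\sO(X)^\times$ and no homotopy in higher degrees.
\end{proof}

For example, the stabilized Hilbert scheme of curves in $\P^3$ has $m$th homotopy group $K_m(k)^4$ for $m\ge2$.

\begin{rem} For $r\ge1$, the cofiber of $G_{(r-1)}(X)\to G_{(r)}(X)$ is Bloch's cycle complex \cite{TechLoc,LevineHC}. Write $\Pi_m^{(r)}$ for the stable homotopy groups of the Hilbert scheme in dimension $r$. For $m\ge2$, the main theorem gives exact sequences
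\[
\Pi_m^{(r-1)}\to\Pi_m^{(r)}\to\CH_r(X,m)\to\Pi_{m-1}^{(r-1)}\to\Pi_{m-1}^{(r)}.
\]
In this sense, a family of subschemes differs stably from its family of cycles by a family of subschemes of smaller dimension.
\end{rem}

\end{document}
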